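\documentclass[10pt,a4paper,reqno]{amsart}

\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[ruled,noline,linesnumbered,noend]{algorithm2e}
\DontPrintSemicolon

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1.}}

\begin{document}
\title[A superlinear bound for hypergraph coloring]{A superlinear lower bound in the Erd\H{o}s--Hajnal problem on hypergraph coloring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $m(n,r)$ be the least number of edges in an $n$-uniform hypergraph with chromatic number greater than $r$. Erd\H{o}s and Lov\'asz suggested that $m(n,2)$ has order $n2^n$. For fixed $r$ the best published lower bound, proved by Cherkashin and Kozik, is $\Omega\left((n/\ln n)^{(r-1)/r}r^n\right)$. We prove that $m(n,r)>n(\ln n)^{1/50}r^{n-1}$ for all $r\geq1000$ and all $n$ above an absolute constant. Thus the $r$-color analogue of the Erd\H{o}s--Lov\'asz conjecture is false for every fixed $r\geq 1000$. The main tool shows that the edges inside a random set of vertices have a fractional cover much cheaper than the uniform one. The case $r=2$ remains open.
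\end{abstract}

\maketitle

A hypergraph $(V,E)$ consists of a finite set $V$ of vertices and a family $E$ of subsets of $V$, called edges. It is \emph{$n$-uniform} when every edge has $n$ vertices, and \emph{$r$-colorable} when $V$ can be split into $r$ classes none of which contains an edge. The Erd\H{o}s--Hajnal problem asks for the least number $m(n,r)$ of edges in an $n$-uniform hypergraph that cannot be split in this way. For fixed $r$, the arguments of Erd\H{o}s \cite{Er63,Er64} give
\[
r^{n-1}\leq m(n,r)=O(n^2r^n),
\]
so the question is the size of the factor in front of $r^n$. For two colors, Erd\H{o}s and Lov\'asz \cite{EL} suggested that this factor is linear in $n$.

Beck \cite{Beck} showed that for $r=2$ the factor is at least $n^{1/3-o(1)}$, and Radhakrishnan and Srinivasan \cite{RS} raised this to $\Omega(\sqrt{n/\ln n})$. After work of Kostochka \cite{Kos} and Pluh\'ar \cite{Pl}, Cherkashin and Kozik \cite{CK} obtained $\Omega((n/\ln n)^{(r-1)/r})$ for every fixed $r$. Akolzin and Shabanov \cite{AS} reached $\Omega(n/\ln n)$ for $r>n$. More results are surveyed in \cite{RC}; see also \cite{Tur} for recent progress on the related Tur\'an problem.

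All these factors are $o(n)$, and $n$ is a natural barrier for recoloring arguments. Take $kr^n$ random edges on $n^2$ vertices and color the vertices at random. When $k\gg n$, a typical vertex lies in $\Theta(k/n)$ monochromatic edges, and it would lie in about as many after a change of color. We pass this barrier with a bounded number of colors.

\begin{theorem}\label{thm:main}
There is $n_0$ such that for all $n\geq n_0$ and all $r\geq1000$,
\[
m(n,r)>n(\ln n)^{1/50}\,r^{n-1}.
\]
In particular, $m(n,r)/(nr^n)\to\infty$ for every fixed $r\geq1000$.
\end{theorem}

In the proof, $r-3$ of the colors receive slightly more than their share of the vertices. This multiplies the number of their monochromatic edges by a small power of $\ln n$, and divides the number for the last three colors by a large power. We destroy the edges of the first kind by erasing the colors of a few vertices that lie in unusually many of them. The erased vertices are handed over to the last three colors.

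Throughout, $n$ is large, and \emph{w.h.p.} means with probability $1-o(1)$, uniformly in the hypergraph. We put
\[
L=\ln n,\qquad \ell=n^{1/100},\qquad B=L^{1/20},\qquad M=\exp(B^3),\qquad\theta=B^{-1/2}.
\]
Note that $L=M^{o(1)}$ and $M=\ell^{o(1)}$. For a vector $x$ indexed by vertices, $\|x\|$ is its Euclidean norm, $x(S)=\sum_{v\in S}x(v)$ and $x^S=\prod_{v\in S}x(v)$.

The last three colors are handled by the following statement.

\begin{theorem}\label{thm:three}
Let $n$ be large. Suppose that $|V|\leq n^2$, that all edges have at most $n$ vertices, and that
\[
\sum_{e\in E}3^{-|e|}\leq\frac n{L^5},\qquad\sum_{e\in E,\ |e|<n/8}3^{-|e|}\leq\frac1L.
\]
Then $(V,E)$ is $3$-colorable.
\end{theorem}

The vertices to be erased are supplied by our main tool.

\begin{theorem}\label{thm:cover}
Fix $s\geq2$. Let $|V|\leq n^2$, and let $E$ be a family of subsets of $V$, possibly with repetitions, of sizes between $\ell/s$ and $\ell$. Let $R$ contain each vertex independently with probability $p=\ell/(sn)$. Call a vertex $v$ \emph{light} if $\sum_{e\ni v}p^{|e|-1}\leq B$, and suppose that at least half of the vertices of every edge are light. Let $\Xi$ be a set of at most $\exp(\ell)$ vectors $\zeta\in[0,n^{-4/5}]^V$ with $\zeta(V)\leq n$.

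Then w.h.p.\ there are nonnegative vectors $\pi,\pi'$ supported on $R$ such that $\pi(e)+\pi'(e)\geq1$ for every edge $e\subseteq R$, and
\[
\max_v\pi(v)\leq\frac M\ell,\qquad\max_{\zeta\in\Xi}\langle\zeta,\pi\rangle\leq\theta,\qquad\|\pi'\|\leq L^{-3}\sqrt{n/\ell}.
\]
\end{theorem}

For comparison, the uniform cover $\pi=(s/\ell)\ind_R$ has $\langle\zeta,\pi\rangle\approx1$ when $\zeta(V)=n$. Nothing is assumed about how the edges intersect.

Theorem \ref{thm:three} is proved by analysing Algorithm \ref{alg}. For $X\subseteq V$, let $N(X)$ be the set of vertices $v$ that belong to an edge $e$ with $e\setminus\{v\}\subseteq X$. This set grows with $X$. The algorithm combines the recoloring method of \cite{Beck,RS}, the random greedy order of \cite{Pl,CK}, and a cyclic shift of colors as in Kozik and Shabanov \cite{KS}.

\begin{algorithm}[!ht]
\caption{Cyclic greedy recoloring}\label{alg}
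give each vertex $v$ a color $\chi(v)\in\mathbb Z_3$ and a birth time $t(v)\in[0,1]$, all uniform and independent\;
put $C_i\gets\chi^{-1}(i)$ and $F_i\gets\emptyset$ for $i\in\mathbb Z_3$\;
\ForEach{$i\in\mathbb Z_3$}{
\ForEach{$v\in C_i$ \textup{with} $t(v)\leq100L/n$\textup{, in order of birth}}{
\If{$v\in N(C_i\setminus F_i)$ \textup{and} $v\notin N(C_{i+1}\cup F_i)$}{add $v$ to $F_i$\;}
}}
\Return the classes $(C_i\setminus F_i)\cup F_{i-1}$\;
\end{algorithm}

\section{Three colors}

\begin{proof}[Proof of Theorem \ref{thm:three}]
The algorithm creates no new monochromatic edge. Indeed, if an edge inside $C_{i+1}\cup F_i$ met $F_i$, its last vertex in $F_i$ would have been refused. So we fix $i$, write $C=C_i$, $A=C_{i+1}$, $F=F_i$, and show that w.h.p.\ $C\setminus F$ contains no edge. Let $k=\sum_e3^{-|e|}$. A vertex is \emph{early} if it is born by time $\tau=100L/n$, and a set is \emph{small} if it has at most $n^2/L^{9/2}$ elements.

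The presence of a third color is used only in the following estimate. Let $X,Y$ be two different initial classes, and let $Q$ be a small set determined by $X$. For an integer $j\geq0$ and $\Delta>0$, put $\varepsilon=\exp(-2\Delta^2L^{9/2}/n^2)$. Then
\begin{equation}\label{eq:bal}
\Pr\bigl[\exists f\in E:\ |f\setminus Y|\leq j,\ |f\cap Y\cap Q|\geq4\Delta\bigr]\leq\bigl(1+k(3n+1)^j\bigr)\varepsilon.
\end{equation}
To see this, condition on $X$. The vertices of $Q\setminus X$ fall into $Y$ independently with probability $1/2$. By Hoeffding's inequality, the bound $|Q\cap Y|\leq|Q\setminus X|/2+\Delta$ fails with probability at most $\varepsilon$. Now take $J\subseteq f$ with $|(f\setminus J)\cap Q|\geq4\Delta$, and condition also on $f\setminus J\subseteq Y$. The mean of $|Q\cap Y|$ rises by at least $2\Delta$, so the same bound \emph{holds} with probability at most $\varepsilon$. Summing $3^{|J|-|f|}\varepsilon$ over all $f$ and all $J\subseteq f$ with $|J|\leq j$ gives \eqref{eq:bal}.

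Let $q=\lceil L\rceil$ and $j=\lceil1000L\rceil$. The following hold w.h.p.
\begin{enumerate}[label=(\alph*)]
\item Every edge inside $C$ has at least $q$ early vertices.
\item If $v\in f\in E$ and $f\setminus(A\cup\{v\})$ consists of early vertices of $C$, then this set has at most $j$ elements.
\item Every edge $f$ with $|f\setminus A|\leq j+1$ satisfies $|f\cap N(C)|\leq1/\tau$.
\item If $|J|\leq qj$ and $N(A\cup J)$ is small, then every edge inside $C$ has at most $n/10^4$ vertices in $N(A\cup J)$.
\end{enumerate}
For (a), w.h.p.\ no edge of size below $n/8$ lies in $C$, and a larger edge has fewer than $q$ early vertices with probability at most $n^{-5}$. The expected number of pairs violating (b) is at most $3kn\sum_{a>j}(100L)^a/a!=o(1)$. As $\Ex|N(C)|\leq3kn$, the set $N(C)$ is w.h.p.\ small. Then (c) follows from \eqref{eq:bal} with $X=C$, $Y=A$ and $\Delta=1/(5\tau)$, where the bound is $\exp(O(L^2)-\Omega(L^{5/2}))$. For (d), apply \eqref{eq:bal} with $X=A$, $Y=C$ and $\Delta=n/40000$ to each of the $\exp(O(L^3))$ sets $J$. In both applications, a set that is not small is replaced by $\emptyset$.

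A sequence $u_1,\dots,u_a$ of distinct vertices of $C$ is a \emph{chain} if $u_l\in N(C\setminus\{u_1,\dots,u_l\})$ for all $l$. Every subset of $F$, listed in order of birth, is a chain. Moving the vertices of a chain from $C$ to $A$ turns $\chi$ into an equally likely coloring $\chi'$, with classes $C'$ and $A'$.

Fix $\chi'$, a set $Z$ and a number $b$. Consider the pairs, consisting of a coloring $\chi$ with $|Z\cap N(C)|\leq b$ and a chain inside $Z$, that lead to $\chi'$. There are at most $b^a$ such pairs with a chain of length $a$. Indeed, the chain determines $\chi$, and we may choose it backwards. Given $u_{l+1},\dots,u_a$, the vertex $u_l$ lies in the known set $Z\cap N(C'\cup\{u_{l+1},\dots,u_a\})$, which is contained in $Z\cap N(C)$. Say that a pair \emph{occurs} if $\chi$ is the initial coloring and the vertices of the chain are early and born in the given order. The probabilities of occurrence of these pairs sum to at most
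\begin{equation}\label{eq:chain}
\Pr[\chi']\sum_{a\geq0}\frac{b^a\tau^a}{a!}=\Pr[\chi']\exp(b\tau).
\end{equation}

Assume (b) and (c), and let $v\in f$ with $f\setminus\{v\}\subseteq A\cup F$. Then $|f\cap N(C)|\leq1/\tau$, and moving the chain $F\cap(f\setminus\{v\})$ gives a coloring with $f\setminus\{v\}\subseteq A'$. By \eqref{eq:chain} with $Z=f\setminus\{v\}$, the expected number of such pairs $(v,f)$ on the event that (b) and (c) hold is at most $3\eu kn$. Hence w.h.p.
\begin{enumerate}[label=(\alph*),resume]
\item the set $N(A\cup F)$ is small.
\end{enumerate}

Finally, assume (a)--(e), and suppose that an edge $e$ lies in $C\setminus F$. Take $q$ early vertices $v_1,\dots,v_q$ of $e$. They were all refused, so they lie in $N(A\cup F)$. Let $J\subseteq F$ be minimal such that they lie in $N(A\cup J)$, and move $J$ to obtain $\chi'$. Let $f_l$ be the first edge, in a fixed order of $E$, that contains $v_l$ and satisfies $f_l\setminus\{v_l\}\subseteq A'$. The set $Z=\bigcup_l(f_l\setminus\{v_l\})$ is determined by $\chi'$ and $v_1,\dots,v_q$. It is disjoint from $e$, and it contains $J$ by minimality. By (b) and (c), we have $|J|\leq qj$ and $|Z\cap N(C)|\leq q/\tau$. By (d) and (e), we have $|e\cap N(A')|\leq n/10^4$.

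We sum \eqref{eq:chain} over $\chi'$, over the edges $e\subseteq C'$ with $|e\cap N(A')|\leq n/10^4$, and over the $q$-subsets of $e\cap N(A')$, each of which is early with probability $\tau^q$. The probability of the situation above is therefore at most
\[
k\,\frac{(n\tau/10^4)^q}{q!}\,\eu^q\leq k\left(\frac{\eu^2}{100}\right)^q=o(1).\qedhere
\]
\end{proof}

\section{Fractional covers}

In this section $V,E,p,R$ are as in Theorem \ref{thm:cover}. Given weights $y_e$ on the edges, the \emph{load} of a vertex is $d(v)=\sum_{e\ni v}y_e$. By duality, the obstacle to a cheap cover is a weighting of the edges inside $R$ whose loads are almost never far above their mean. The next lemma excludes such weightings, however they depend on $R$.

\begin{lemma}\label{lem:tail}
Let $V_0$ be a set of light vertices, and let $Q\geq p|V_0|$ be positive. Let $y_e\in[0,1]$ be functions of $R$, with $y_e=0$ unless $e\subseteq R$. Suppose that
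\[
\Ex\sum_ey_e\leq\frac Q\ell,\qquad\Ex\sum_{v\in V}d(v)^2\leq L^6Q,\qquad\Ex\sum_{u\in V_0}d(u)\geq\frac QB.
\]
Then $\Ex\sum_{u\in V_0}(d(u)-1)_+>Q/M$.
\end{lemma}

The idea is to plant many almost disjoint edges through one vertex. A single edge has so many vertices that it cannot detect the other planted edges, so it keeps its usual weight. Together the planted edges then overload their common vertex.

\begin{proof}
Suppose that the conclusion fails. Below, $u$ always ranges over $V_0$. Put
\[
\kappa=\frac1{10B^2},\qquad D=\lceil8/\kappa\rceil,\qquad A=\bigl(\lceil2B^3\rceil+1\bigr)\frac2\kappa.
\]
Then $A=O(B^5)$, and both $A^D$ and $(12B)^D$ are $M^{o(1)}$.

\step{Revealing $R$ gradually}
Let $R_0$ contain each vertex independently with probability $\eu p$. Delete its vertices independently at rate $1$, and let $R_t$ be the set left at time $t\in[0,1]$. We may take $R=R_1$. Let $y_e(t)$, $d(v,t)$ and $w_e(t)$ be the conditional expectations of $y_e$, $d(v)$ and $\ind[e\subseteq R]$, given the history up to time $t$. These are right-continuous martingales, and
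\[
y_e(t)\leq w_e(t)=\ind[e\subseteq R_t]\exp(-|e|(1-t)).
\]
So $w_e$ grows at relative rate $|e|$ until a vertex of $e$ is deleted. We will consider products of stopped copies of these processes. If the factors not yet stopped belong to edges $e_1,\dots,e_j$, such a product has drift equal to its value times
\begin{equation}\label{eq:drift}
|e_1|+\dots+|e_j|-|e_1\cup\dots\cup e_j|.
\end{equation}

With the convention $\inf\emptyset=\infty$, define
\begin{gather*}
\tau_e=\inf\{t:y_e(t)<\kappa w_e(t)\},\qquad a_u(t)=\sum_{e\ni u,\ \tau_e>0}w_e(t\wedge\tau_e),\\
\sigma_u=\inf\{t:d(u,t)\geq2\text{ or }a_u(t)\geq A\},\qquad w_{ue}(t)=w_e(t\wedge\tau_e\wedge\sigma_u).
\end{gather*}
The martingale $a_u$ has no upward jumps, and it vanishes unless $u\in R_0$. For every $v\in V$,
\begin{equation}\label{eq:running}
\sum_{e\ni v,\ \tau_e>t}w_e(t)\leq d(v,t)/\kappa.
\end{equation}
In particular, if $\sigma_u>0$ then $a_u(0)\leq2/\kappa$ and $a_u(t\wedge\sigma_u)\leq A$ for all $t$.

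By Doob's inequality, $d(u,t)$ reaches $2$ with probability at most $\Ex(d(u)-1)_+$. At any earlier stopping time, \eqref{eq:running} shows that $a_u$ can never again fall more than $2/\kappa$ below its current value. So it later rises by $2/\kappa$ with probability at most $1/2$. Hence $a_u$ reaches $A$ before $d(u,t)$ reaches $2$ with probability at most $\eu p\,2^{-2B^3}\leq\eu p/M$. It follows that $\sum_u\Pr[\sigma_u\leq1]\leq4Q/M$, and so
\begin{equation}\label{eq:stopped}
\Ex\sum_ud(u)\ind[\sigma_u\leq1]\leq5Q/M.
\end{equation}

\step{A time with few large overlaps}
For edges $e,e'\ni u$, possibly equal, let
\[
f_{uee'}(t)=\Ex\bigl[w_e(t)w_{e'}(t)\ind[t<\tau_e\wedge\tau_{e'}\wedge\sigma_u]\bigr].
\]
We apply \eqref{eq:drift} to $w_{ue}w_{ue'}$ on the event $\tau_e\wedge\tau_{e'}\wedge\sigma_u>0$ and sum. Since $a_u(1\wedge\sigma_u)\leq A$ when $\sigma_u>0$,
\[
\sum_{u}\sum_{e,e'\ni u}|e\cap e'|\int_0^1f_{uee'}(t)\,dt\leq\eu QA^2.
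\]
Let $I=\lfloor L/(200B^3)\rfloor$. No point lies in more than two of the intervals
\[
[1-M^{-i}-M^{1-i},\,1-M^{-i}],\qquad2\leq i\leq I+1.
\]
Choose $i$ for which the contribution of this interval to the sum is at most $2\eu QA^2/I$. Put $t_0=1-M^{-i}$ and $h=M^{i-1}$. Then
\[
h\leq\sqrt\ell,\qquad h(1-t_0)=1/M.
\]
For $t\leq t_0$, \eqref{eq:drift} gives $f_{uee'}(t_0)\leq\exp(|e\cap e'|(t_0-t))f_{uee'}(t)$. When $|e\cap e'|>h$, we average this over $t\in[t_0-1/|e\cap e'|,t_0]$, which lies in the chosen interval. As $L=B^{20}$, we get
\begin{equation}\label{eq:gap}
\sum_u\ \sum_{e,e'\ni u,\ |e\cap e'|>h}f_{uee'}(t_0)\leq\frac{2\eu^2QA^2}I=O(Q/B^7).
\end{equation}

\step{Stars}
An edge is \emph{ready} if $\tau_e>t_0$ and $y_e(t_0)\geq2\kappa w_e(t_0)$. A \emph{star} is a sequence $(u;e_1,\dots,e_D)$ in which $\sigma_u>t_0$, the edges $e_i$ are ready and contain $u$, and $|e_i\cap e_j|\leq h$ for $i\neq j$. The edges of a star are distinct because $h<\ell/s$. Let
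\[
Z=\sum_{\text{stars}}\ \prod_{i=1}^Dw_{e_i}(t_0).
\]
We claim that
\begin{equation}\label{eq:Z}
\Ex Z\geq Q(12B)^{-D}=QM^{-o(1)}.
\end{equation}

If $\sigma_u>t_0$, let $x_u$ be the sum of $w_e(t_0)$ over ready edges $e\ni u$. Let $z_u$ be the sum of $w_e(t_0)w_{e'}(t_0)$ over ordered pairs of such edges with $|e\cap e'|>h$. If $\sigma_u\leq t_0$, put $x_u=z_u=0$. Optional stopping at $t_0\wedge\tau_e$ gives $\Ex\bigl[y_e\ind[e\text{ is not ready}]\bigr]\leq2\kappa p^{|e|}$. By \eqref{eq:stopped} and the lightness of $V_0$,
\[
\Ex\sum_ux_u\geq\frac QB-2\kappa BQ-\frac{5Q}M\geq\frac{3Q}{4B}.
\]
The vertices with $x_u\leq1/(12B)$ contribute at most $\eu Q/(12B)\leq Q/(4B)$. Among the others, those with $z_u>x_u^2/D^2$ satisfy $x_u\leq12BD^2z_u$, so by \eqref{eq:gap} they contribute $O(Q/B^2)$. The remaining vertices contribute at least $Q/(4B)$. At each of them, the stars have total weight at least
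\[
x_u^D-\binom D2z_ux_u^{D-2}\geq\frac{x_u}2(12B)^{1-D}.
\]
This proves \eqref{eq:Z}.

\step{Two estimates}
Let $y'_e=y_e\ind[\tau_e=\infty]$ and
\[
\Sigma=\Ex\sum_{\text{stars}}y'_{e_1}\prod_{i=2}^Dw_{ue_i}(1).
\]
We first bound $\Sigma$ from above. If $\sigma_u=\infty$, then $d(u)<2$ and $y'_e=y'_ew_{ue}(1)$. By symmetry in $e_1,\dots,e_D$, the stars at $u$ then contribute at most $2/D$ times the sum of their products $\prod_{i=1}^Dw_{ue_i}(1)$. For a star, \eqref{eq:drift} is at most $D^2h$, so after time $t_0$ the expectation of its product grows by a factor of at most $\exp(D^2/M)\leq2$. If $\sigma_u\leq1$, the stars at $u$ contribute at most $d(u)A^{D-1}$. With \eqref{eq:stopped}, this gives
\begin{equation}\label{eq:upper}
\Sigma\leq\frac4D\,\Ex Z+\frac{5QA^{D-1}}M\leq\frac\kappa2\,\Ex Z+QM^{-1+o(1)}.
\end{equation}

For the lower bound, let $e$ be ready and $t\geq t_0$. Let $G_e(t)$ be the sum of $\prod_{i=2}^Dw_{ue_i}(t)$ over the stars with $e_1=e$. Then
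\[
\Sigma=\Ex\sum_ey'_eG_e(1),\qquad Z=\sum_ew_e(t_0)G_e(t_0),
\]
where the sums run over ready edges. By optional stopping at $\tau_e$, the conditional expectation of $y'_e$ at time $t_0$ is at least $y_e(t_0)-\kappa w_e(t_0)\geq\kappa w_e(t_0)$. Therefore
\begin{equation}\label{eq:frozen}
\Ex\sum_ey'_eG_e(t_0)\geq\kappa\,\Ex Z.
\end{equation}

It remains to show that $G_e$ hardly decreases. Condition on $e\subseteq R$. The vertices outside $e$ are still deleted independently at rate $1$. Let $\Delta_{ev}(t)$ be the amount by which $G_e$ drops if $v\in R_t\setminus e$ is deleted at time $t$. Between deletions, $G_e$ grows at rate at least $\sum_v\Delta_{ev}$. Hence $G_e(1\wedge\tau_e)\geq G_e(t_0)+N_e$, where $N_e$ is the compensated sum of the jumps of $G_e$ during $(t_0,1\wedge\tau_e]$. The variance formula for a compensated jump process gives
\[
\Ex\sum_eN_e^2\ind[e\subseteq R]=\Ex\int_{t_0}^1\sum_{e:\,\tau_e>t}w_e(t)\sum_v\Delta_{ev}(t)^2\,dt.
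\]

Fix $t$. Let $c_{ee'}$ be the number of vertices $u\in e\cap e'\cap V_0$ with $\sigma_u>t$ if $|e\cap e'|\leq h$, and let $c_{ee'}=0$ otherwise. Then
\[
\Delta_{ev}\leq DA^{D-2}\sum_{e'\ni v,\ \tau_{e'}>t}w_{e'}(t)c_{ee'},\qquad\sum_{e:\,\tau_e>t}w_e(t)c_{ee'}^2\leq h\ell A.
\]
The second bound holds because $c_{ee'}\leq h$, $|e'|\leq\ell$, and $a_u(t)\leq A$ whenever $\sigma_u>t$. By Cauchy--Schwarz and \eqref{eq:running}, the integrand is at most $D^2A^{2D}h\ell\,\kappa^{-2}\sum_vd(v,t)^2$. Since $\Ex\sum_vd(v,t)^2\leq L^6Q$ and $h(1-t_0)=1/M$, the expected integral is at most $\ell QM^{-1+o(1)}$. Also $\Ex\sum_ey_e^2\leq Q/\ell$, so another application of Cauchy--Schwarz gives $\Ex\sum_ey'_e|N_e|\leq QM^{-1/2+o(1)}$. With \eqref{eq:frozen},
\[
\Sigma\geq\kappa\,\Ex Z-QM^{-1/2+o(1)}.
\]
This contradicts \eqref{eq:Z} and \eqref{eq:upper}.
\end{proof}

To treat all vectors of $\Xi$ at once we use Talagrand's inequality \cite[Theorem 4.1.1]{Tal}. For an event $\mathcal A$ in a product space, let
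\[
d_T(x,\mathcal A)=\sup_{a\geq0,\ \|a\|\leq1}\ \inf_{x'\in\mathcal A}\ \sum_{v:\,x_v\neq x'_v}a(v).
\]
Then $\Pr[\mathcal A]\Pr[d_T(x,\mathcal A)\geq t]\leq\exp(-t^2/4)$ for all $t\geq0$.

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Fix $b:V\to[1,\infty)$ with $b(V)\leq2n^2$. Call $R$ \emph{$(b,a)$-flat} if there are weights $y_e\geq0$ on the edges inside $R$ such that
\begin{equation}\label{eq:flat}
an\leq\sum_ey_e\leq n,\qquad\sum_v\Bigl(d(v)-\frac{b(v)}\theta\Bigr)_+\leq\frac{\ell n}M,\qquad\sum_vd(v)^2\leq L^6\ell n.
\end{equation}

We first show that $R$ is $(b,\frac12)$-flat with probability at most $1/2$. Suppose not. Choose such weights when they exist, and put $y=0$ otherwise. The light vertices have expected total load at least $\ell n/(8s)$. The expected number of vertices of $R$ with $b(v)>L^7$ is at most $\ell n/L^7$, so by Cauchy--Schwarz their expected total load is at most $\ell n/\sqrt L$. Hence for some $t\geq1$ the set $V_0$ of light vertices with $t\leq b(v)<2t$ has expected total load $\Omega(\ell n/\ln L)$.

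Put $Q=\ell n/t\geq p|V_0|$ and $y^*_e=\min(1,\theta y_e/2t)$. The new loads satisfy
\[
\min(1,\theta d/2t)\leq d^*\leq\theta d/2t,
\]
and \eqref{eq:flat} gives $\sum_{V_0}(\theta d/2t-1)_+\leq Q/M$. Thus
\[
\Ex\sum_{V_0}d^*\geq\Omega(\theta Q/\ln L)-Q/M\geq Q/B,\qquad\sum_{V_0}(d^*-1)_+\leq Q/M.
\]
The other two hypotheses of Lemma \ref{lem:tail} follow from \eqref{eq:flat}, so we have a contradiction.

Next, let $R$ be $(b,1)$-flat with weights $y$, and let $R'$ be any set that is not $(b,\frac12)$-flat. Restricting $y$ to the edges inside $R'$ preserves the upper bounds in \eqref{eq:flat}, so it leaves total weight below $n/2$. Hence $d(R\setminus R')\geq n/2$, while $\|d\|\leq L^3\sqrt{\ell n}$. By Talagrand's inequality,
\begin{equation}\label{eq:tal}
\Pr[R\text{ is }(b,1)\text{-flat}]\leq2\exp\left(-\frac n{16\ell L^6}\right).
\end{equation}

Add the zero vector to $\Xi$. We approximate convex combinations by sampling, as in Alth\"ofer \cite{Alt}. Given a convex combination $\omega$ of $\Xi$, let $\omega'$ be the average of $\lceil\sqrt n\rceil$ independent samples from it. By Hoeffding's inequality, $\omega(v)>\omega'(v)+1/n$ has probability at most $\exp(-2n^{1/10})$. So for some choice of the samples $n\omega\leq b$, where $b=n\omega'+1$. There are at most $\exp(n^{0.6})$ functions $b$ of this form, and they all satisfy $b(V)\leq2n^2$. By \eqref{eq:tal}, w.h.p.\ $R$ is $(b,1)$-flat for none of them. Assume this, and assume that $R$ contains an edge, since otherwise there is nothing to prove.

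Let $\mathcal K$ be the set of pairs $(\pi,\pi')$ of nonnegative vectors on $R$ with $\max\pi\leq M/\ell$ and $\|\pi'\|\leq L^{-3}\sqrt{n/\ell}$. Take $\omega$ as above, and any weights $y\geq0$ of total $n$ on the edges inside $R$. Then
\[
\max_{\mathcal K}\left(\frac{\langle d,\pi+\pi'\rangle}n-\frac{\langle\omega,\pi\rangle}\theta\right)=\frac M{\ell n}\sum_v\Bigl(d(v)-\frac{n\omega(v)}\theta\Bigr)_++\frac{\|d\|}{L^3\sqrt{\ell n}}\geq1,
\]
because \eqref{eq:flat} fails. By the minimax theorem, a single pair in $\mathcal K$ satisfies
\[
\pi(e)+\pi'(e)\geq1+\max_{\zeta\in\Xi}\langle\zeta,\pi\rangle/\theta
\]
for all edges $e\subseteq R$. Divide both vectors by the right-hand side.
\end{proof}

\section{$r$-coloring}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to show, for each $r$ with $1000\leq r<2000$ and large $n$, that every $n$-uniform hypergraph with at most $nL^{1/50}r^n$ edges is $r$-colorable. Indeed, write a general $r$ as $r_1+\dots+r_g$ with all $r_i$ in this range. As in \cite[Lemma 1]{CP}, put each vertex into the $i$th of $g$ parts with probability $r_i/r$. If $m_i$ edges fall inside the $i$th part, then $\Ex\sum_im_ir_i^{-n}\leq|E|r^{1-n}$. So for some partition every part can be colored with its own $r_i$ colors. From now on $r$ is fixed, and implied constants may depend on it.

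Map the vertices independently and uniformly to a set of $n^2$ points. A proper coloring of the image pulls back to a proper coloring. The number $X$ of vertices that an edge loses is stochastically dominated by $\mathrm{Bin}(n,1/n)$. Thus $\Ex r^X\leq\eu^r$ and $\Pr[X\geq n/10]\leq2^nn^{-n/10}$. We may therefore assume that
\[
|V|\leq n^2,\qquad0.9n\leq|e|\leq n\ \text{ for all }e\in E,\qquad\sum_er^{-|e|}=O(nL^{1/50}).
\]
Put $s=r-3$, $\rho=\ell/n$ and
\[
q=\frac1r\Bigl(1+\frac{\ln L}{40n}\Bigr),\qquad q'=\frac{1-sq}3=\frac1r\Bigl(1-\frac{s\ln L}{120n}\Bigr).
\]
Since $s\geq997$,
\begin{equation}\label{eq:K}
\sum_eq^{|e|}=O(nL^{0.045}),\qquad\sum_e(q')^{|e|}\leq n/L^7.
\end{equation}

The coloring is built in four phases.
\begin{enumerate}
\item Each vertex joins the \emph{pool} $P$ with probability $\alpha=3q'/(1-\rho)$. Otherwise it gets a uniformly random color from $\{1,\dots,s\}$.
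\item Each vertex of $P$ joins a set $U$ with probability $\rho$. In that case it gets a uniformly random color from $\{1,\dots,s\}$.
\item We erase the colors on a set $T\subseteq U$ that meets all monochromatic edges.
\item We color $P'=(P\setminus U)\cup T$ with the last three colors.
\end{enumerate}

\step{The first two phases}
After Phase 2, each vertex independently has color $i$ with probability $q$. So w.h.p.\ at most $n\sqrt L$ edges are monochromatic. Call $e\cap P$ the \emph{trace} of $e$. Let $E_i$ be the family of edges $e$ such that $e\setminus P$ has color $i$ and the trace has size between $\ell/s$ and $\ell$. Given that an edge is monochromatic, the size of its trace is binomial with mean between $2\ell/s$ and $4\ell/s$. Hence w.h.p., for every $i$, all edges of color $i$ belong to $E_i$.

Let $p=\rho/s$. Let $H$ be the set of $v\in P$ such that $\sum_{e\in E_i,\,e\ni v}p^{|e\cap P|-1}>B$ for some $i$. Let $\cF$ be the family of edges inside $P$, and put $W=\sum_{f\in\cF}((1-\rho)/3)^{|f|}$. These objects are determined by Phase 1, and
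\[
\Ex|H|\leq\frac sB\sum_e|e|\,\alpha\,q^{|e|-1},\qquad\Ex W=\sum_e(q')^{|e|}.
\]
By \eqref{eq:K}, w.h.p.
\begin{equation}\label{eq:HW}
|H|\leq n^2L^{-0.004},\qquad W\leq n/L^6.
\end{equation}
All remaining estimates are conditional on an outcome of Phase 1 that satisfies \eqref{eq:HW}. Note that $\sum_{f\in\cF}3^{-|f|}\leq n\exp(2\ell)$.

\step{Sorting the edges of the pool}
Put $\Lambda=6\ln L$ and $\gamma=52s\Lambda/n$. For $f\in\cF$ let
\[
\nu_f=3^{-|f|}\exp(-\gamma|f\cap H|),\qquad\mu_f=\nu_f(1-\rho)^{|f|}.
\]
For a subfamily of $\cF$, let $\mu(S)$ be the sum of $\mu_f$ over its members $f\supseteq S$. Define a vector $\xi_S$ by $\xi_S(v)=\mu(S\cup\{v\})/\mu(S)$ for $v\notin S$ and $\xi_S(v)=0$ for $v\in S$. If $\mu(S)=0$, put $\xi_S=0$. The entries of $\xi_S$ lie in $[0,1]$ and sum to at most $n$. The subfamily is \emph{$\lambda$-diffuse} if
\[
\|\xi_S\|^2\leq\lambda+|S|L^2\quad\text{for all }S.
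\]

Start with $\cF$ and $\lambda=L^2$. While some $S$ violates this inequality for the current family, \emph{record} the vector $\xi_S$ and remove all edges $f\supseteq S$ with $\xi_S(f)\geq\|\xi_S\|^2/2$. The $\mu$-weighted mean of $\xi_S(f)$ over $f\supseteq S$ is $\|\xi_S\|^2$, and $\xi_S(f)\leq n$. So each step removes at least a $1/n$ fraction of $\mu(S)$. Positive values of $\mu(S)$ lie in $[4^{-n},n]$, so each $S$ is used at most $2n^2$ times. What remains is a $\lambda$-diffuse family $\cF_\lambda$.

Repeat this with the removed edges and with $\lambda$ doubled, as long as $\lambda\leq n^{1/10}$. Let $\cF_\infty$ consist of the edges removed in the last round. Then
\begin{equation}\label{eq:recorded}
\sum_{\xi\text{ recorded}}\exp(-\|\xi\|^2/72)\leq\sum_\lambda\sum_{j\geq0}2n^{2j+2}\exp\bigl(-(\lambda+jL^2)/72\bigr)=o(1).
\end{equation}

From now on, $\mu(S)$ and $\xi_S$ refer to one of the final families $\cF_\lambda$ with $\lambda<\infty$. Adding the elements of a set one at a time gives two bounds. First,
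\begin{equation}\label{eq:l2}
\sum_{|S|=j}\mu(S)^2\leq\frac{\mu(\emptyset)^2}{j!}\prod_{i=0}^{j-1}(\lambda+iL^2).
\end{equation}
Second, if $x\geq0$ and $\langle\xi_S,x\rangle\leq a+|S\setminus J|/2$ for all $S\supseteq J$, then
\begin{equation}\label{eq:series}
\sum_{S:\,S\cap J=\emptyset}\mu(J\cup S)\,x^S\leq\mu(J)\sum_{j\geq0}\frac1{j!}\prod_{i=0}^{j-1}\Bigl(a+\frac i2\Bigr)=4^a\mu(J).
\end{equation}

\step{Choosing $T$}
Write $\xi_S=\xi_S^-+\xi_S^+$, where $\xi_S^-$ keeps the entries that are at most $n^{-4/5}$. Let $\Xi$ consist of the vectors $\xi_S^-$ with $|S|\leq\sqrt\ell$, for all $\lambda$. This set is determined by Phase 1, and $|\Xi|\leq\exp(\ell)$.

For each color $i$, apply Theorem \ref{thm:cover} to those traces of edges of $E_i$ that have at most half of their vertices in $H$. Here $R$ is the set of vertices of $U$ with color $i$. Adding the results, we w.h.p.\ obtain vectors $\pi,\pi'$ on $U$ with
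\[
\max\pi\leq M/\ell,\qquad\max_{\zeta\in\Xi}\langle\zeta,\pi\rangle\leq s\theta,\qquad\|\pi'\|\leq sL^{-3}\rho^{-1/2}.
\]
Every monochromatic edge has $\pi(e)\geq1/2$, or $\pi'(e)\geq1/2$, or at least $\ell/(2s)$ vertices in $U\cap H$.

For $x\in[0,1]^P$, the Chernoff bound gives $\Pr[x(U)\geq2\rho\,x(P)+t]\leq\exp(-t)$. So w.h.p.
\[
x(U)\leq2\rho\,x(P)+3(|S|+1)L\qquad\text{for all $\lambda$, all $S$ and }x\in\{\xi_S,\xi_S^+\}.
\]
If $|S|\leq\sqrt\ell$, then $\xi_S^+(P)\leq n^{4/5}\|\xi_S\|^2\leq2n^{9/10}$, and so $\langle\xi_S,\pi\rangle\leq s\theta+O(ML/\sqrt\ell)$. If $|S|>\sqrt\ell$, then $\langle\xi_S,\pi\rangle\leq(M/\ell)\,\xi_S(U)=O(|S|M/\sqrt\ell)$. In both cases
\begin{equation}\label{eq:test}
52\Lambda\langle\xi_S,\pi\rangle\leq1+|S|/2.
\end{equation}

We take $T=T_1\cup T_2\cup T_3$, where each part is sampled with fresh independent coins. The set $T_1$ contains each $v\in U$ with probability $2\Lambda\pi(v)$. The set $T_2$ contains each $v\in U\cap H$ with probability $2s\Lambda/\ell$. A monochromatic edge with $\pi'(e)<1/2$ misses $T_1\cup T_2$ with probability at most $\exp(-\Lambda)=L^{-6}$. So w.h.p.\ at most $n/L^5$ such edges are missed. Let $X$ be the union of their traces, and put
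\[
\phi=6L\pi'+(3sL/\ell)\ind_X.
\]
Then $\|\phi\|=O(L^{-3/2}\rho^{-1/2})$, so
\begin{equation}\label{eq:phi}
26\|\phi\|\leq\rho^{-1/2}/(2L).
\end{equation}
The set $T_3$ contains each $v\in U$ with probability $\min(1,\phi(v))$. It misses any remaining monochromatic edge with probability at most $n^{-3}$. Hence w.h.p.\ $T$ meets all monochromatic edges.

\step{The edges inside $P'$}
Fix $\lambda<\infty$. For $|J|\leq10\ell$, let $Y_J$ be the sum of $\nu_f$ over the edges $f\in\cF_\lambda$ with $J\subseteq f$ and $(f\setminus J)\cap U=\emptyset$. Then $\Ex Y_J=(1-\rho)^{-|J|}\mu(J)$.

Let $g=\lceil n^{1/50}\rceil$. We expand $\Ex Y_J^g$ and sum over the $g$ edges one at a time. Let $Z$ be the union of the earlier edges, with $J$ removed. The sum over the next edge is
\[
\sum_{f\supseteq J}\nu_f(1-\rho)^{|f\setminus(J\cup Z)|}\leq(1-\rho)^{-|J|}\sum_{S\subseteq Z}\mu(J\cup S)(2\rho)^{|S|}\leq2\,\Ex Y_J.
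\]
The last step is \eqref{eq:series} with $x=2\rho\ind_Z$ and $a=1/2$. It applies because $\|x\|\leq2\rho\sqrt{gn}=O(n^{-0.48})$ and $\|\xi_S\|^2\leq2n^{1/10}+|S\setminus J|L^2$. By Markov's inequality, $Y_J>4\Ex Y_J$ has probability at most $2^{-g}$. There are only $\exp(O(\ell L))$ pairs $(\lambda,J)$, so w.h.p.\ $Y_J\leq4\cdot2^{|J|}\mu(J)$ for all of them. In that case, whatever $T$ is,
\begin{equation}\label{eq:pool}
\sum_{\substack{f\in\cF_\lambda,\ f\subseteq P'\\|f\cap U|\leq10\ell}}\nu_f\leq4\sum_{J\subseteq T}2^{|J|}\mu(J)=4\sum_{f\in\cF_\lambda}\mu_f3^{|f\cap T|}\leq4\sum_{i=1}^3\sum_{f\in\cF_\lambda}\mu_f27^{|f\cap T_i|}.
\end{equation}
The edges with $|f\cap U|>10\ell$ have expected total $\nu$-weight at most $n\exp(2\ell)(\eu/10)^{10\ell}\leq1/n$.

We now bound the expectations of the three inner sums in \eqref{eq:pool}. Averaging the first over $T_1$ gives $\sum_S\mu(S)(52\Lambda\pi)^S$, which is at most $4W$ by \eqref{eq:series} and \eqref{eq:test}. Averaging the second over $U$ and $T_2$ gives $\sum_f\mu_f(1+\gamma)^{|f\cap H|}\leq W$. Averaging the third over $T_3$, and using Cauchy--Schwarz and \eqref{eq:phi}, gives at most
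\[
\sum_{S\subseteq U}\mu(S)(26\phi)^S\leq\sum_{j\geq0}\frac{\rho^{-j/2}}{(2L)^j\sqrt{j!}}\Bigl(\sum_{S\subseteq U,\ |S|=j}\mu(S)^2\Bigr)^{1/2}.
\]
The right-hand side depends only on $U$. By Jensen's inequality and \eqref{eq:l2}, its expectation is at most
\[
W\sum_{j\geq0}\frac1{j!}\prod_{i=0}^{j-1}\Bigl(\frac{\sqrt\lambda}{2L}+\frac i2\Bigr)=2^{\sqrt\lambda/L}\,W.
\]
Let $\mathcal G$ be the intersection of all events shown so far to hold w.h.p. We have proved that
\begin{equation}\label{eq:poolfinal}
\Ex\Bigl[\ind_{\mathcal G}\sum_{f\in\cF_\lambda,\ f\subseteq P'}\nu_f\Bigr]=O\bigl(2^{\sqrt\lambda/L}\,n/L^6\bigr).
\end{equation}

\step{The last phase}
Independently of Phases 2 and 3, mark each vertex of $P$ with each of the last three colors with probability $1/6$, and leave it \emph{free} with probability $1/2$. The marked vertices of $P'$ receive their marks as colors. If $f\subseteq P'$ and all marks on $f$ agree, the set of free vertices of $f$ is a \emph{residual edge}. It suffices to $3$-color the residual edges properly.

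For a color $c$, let $\eta_c(v)=\ind[v\text{ has mark }c]-1/6$. Let $\mathcal B$ be the event that, for all three colors $c$,
\[
6\gamma\,\eta_c(H)\leq1\qquad\text{and}\qquad\langle\xi,\eta_c\rangle\leq\|\xi\|^2/12\ \text{ for all recorded }\xi.
\]
By \eqref{eq:HW} we have $\gamma^2|H|=o(1)$. So $\mathcal B$ holds w.h.p., by Hoeffding's inequality and \eqref{eq:recorded}.

Give a residual edge $e$ the weight $3^{-|e|}$. Let $\Pr_{f,c}$ be the law under which each vertex of $f$ is free or has mark $c$, with probability $1/2$ each, and the other vertices are marked as before. On the event $\mathcal B$, an edge $f\subseteq P'$ contributes expected residual weight at most $3^{-|f|}\sum_c\Pr_{f,c}[\mathcal B]$. Under $\Pr_{f,c}$, the vector $\eta_c$ has mean $\ind_f/3$. By Markov's inequality and Hoeffding's bound for exponential moments,
\[
{\Pr}_{f,c}[\mathcal B]\leq\exp\bigl(1-2\gamma|f\cap H|+\tfrac92\gamma^2|H|\bigr)\leq3\exp(-2\gamma|f\cap H|).
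\]

If $f\in\cF_\lambda$ with $L^2<\lambda<\infty$, then some recorded vector has $\|\xi\|^2>\lambda/2$ and $\xi(f)\geq\|\xi\|^2/2$. Under $\Pr_{f,c}$, the mean of $\langle\xi,\eta_c\rangle$ is at least $\|\xi\|^2/6$, so $\Pr_{f,c}[\mathcal B]\leq\exp(-\lambda/144)$. The geometric mean of the two bounds gives
\[
3^{-|f|}\,{\Pr}_{f,c}[\mathcal B]\leq2\nu_f\exp(-\lambda/288).
\]
For $\lambda=L^2$ the same inequality holds without the last factor. For $f\in\cF_\infty$ we have $\Pr_{f,c}[\mathcal B]\leq\exp(-n^{1/10}/144)$, so these edges contribute $o(1)$ in total.

Summing \eqref{eq:poolfinal} over $\lambda$ with these factors, we find that the expected residual weight on $\mathcal G\cap\mathcal B$ is $O(n/L^6)$. Hence w.h.p.\ the residual weight is at most $n/L^5$. Under $\Pr_{f,c}$, the number of free vertices of $f$ is $\mathrm{Bin}(|f|,1/2)$. So the residual edges with fewer than $n/8$ vertices have expected total weight $\exp(-\Omega(n))$, and w.h.p.\ their weight is at most $1/L$. Theorem \ref{thm:three} now colors the free vertices of $P'$. In the resulting coloring no edge is monochromatic in one of the last three colors, and by the choice of $T$ none is monochromatic in one of the first $s$.
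\end{proof}

\section{Remarks}
\begin{enumerate}
\item Theorem \ref{thm:main} does not decide the conjecture of Erd\H{o}s and Lov\'asz, which concerns $r=2$. Estimate \eqref{eq:bal} needs a third color. Many more colors are needed in \eqref{eq:K}, where the small gains in the first $s$ colors must pay for the loss of $L^5$ in Theorem \ref{thm:three}. The constants $1000$ and $1/50$ have not been optimized.
\item The gain comes from vertices whose degree inside a color class is far above its mean. A random hypergraph with $n^2$ vertices has no such vertices once it has many more than $n\ln n\cdot r^n$ edges. We therefore do not expect this method to go beyond the factor $n\ln n$.
\item Keeping some colors in reserve for the vertices erased from a random coloring is an idea of Alon \cite{Alon}, also used in \cite{AS}. Here the reserved colors are nearly as heavily used as the others, which is why we must control how the erased vertices interact with the pool. The sorting of the pool by the links of vertex sets is in the spirit of the spread approximations of Kupavskii and Zakharov \cite{KZ}.
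\item The proof uses the total number of edges in several union bounds. It does not give a version for bounded edge degrees, such as those in \cite{RS,CK}.
\end{enumerate}

\end{document}
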